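# The cone theorem for log canonical pairs in positive characteristic

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the cone theorem, with the optimal length bound, for log canonical pairs of any dimension over an algebraically closed field of any positive characteristic. We do not assume resolution of singularities or any condition on $F$-singularities. The main step is a lower bound for the dimension of the deformation space of a curve that may lie entirely in the singular locus. We deduce that the augmented base locus of a nef divisor $K_X+B+A$, with $A$ ample, is covered by rational curves of degree zero, and that log canonical Fano varieties are rationally chain connected.

## 1. Introduction

Throughout, $k$ is an algebraically closed field of characteristic $p>0$. A *pair* $(X,B)$ is a normal quasi-projective variety $X$ with an effective $\mathbb R$-divisor $B$ such that $K_X+B$ is $\mathbb R$-Cartier. It is *log canonical* (lc) if every prime divisor over $X$ has nonnegative log discrepancy. We write $n=\dim X$. A *rational curve* is the image of a nonconstant morphism from $\mathbb P^1$.

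### Results

**Theorem 1 (Cone theorem).** *Let $(X,B)$ be an lc pair and $X\to T$ a projective morphism to a quasi-projective variety. The $(K_X+B)$-negative extremal rays of $\overline{NE}(X/T)$ are spanned by countably many rational curves $\ell_j$ with*
$$0<-(K_X+B)\cdot \ell_j\le n+1,$$
*and*
$$\overline{NE}(X/T)=\overline{NE}(X/T)_{K_X+B\ge0}+\sum_j\mathbb R_{\ge0}[\ell_j].$$
*For each relatively ample $\mathbb R$-divisor $H$, only finitely many of these rays are $(K_X+B+H)$-negative.*

This follows from a Miyaoka–Mori theorem with no restriction on the position of the curve.

**Theorem 2 (Bend-and-break).** *In the setting of Theorem 1, let $\Gamma$ be an integral curve in a fibre with $(K_X+B)\cdot\Gamma<0$, and let $H$ be a relatively ample $\mathbb R$-divisor. Through every point of $\Gamma$ there is a rational curve $\ell$ in that fibre with*
$$H\cdot\ell\le (n+1)\,\frac{H\cdot\Gamma}{-(K_X+B)\cdot\Gamma}.$$

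**Theorem 3.** *Let $(X,B)$ be a projective lc pair and $A$ an ample $\mathbb R$-divisor such that $L=K_X+B+A$ is nef. Then $\mathbf B_+(L)$ is the union of the rational curves $\ell$ with $L\cdot\ell=0$ and $A\cdot\ell\le n+1$.*

**Theorem 4.** *If $(X,B)$ is a projective lc pair and $-(K_X+B)$ is ample, then $X$ is rationally chain connected.*

The new ingredient is the following estimate. For a morphism $f:C\to X$ from a smooth projective curve, let $f_e:C_e\to X$ be its composite with the $k$-linear Frobenius $C_e\to C$ of degree $p^e$.

**Theorem 5.** *Let $(X,B)$ be an lc pair and $\Gamma\subset X$ an integral projective curve. There are a smooth connected projective curve $C$, a surjection $f:C\to\Gamma$ and a constant $c$ such that, for infinitely many $e$,*
$$\dim_{[f_e]}\operatorname{Hom}(C_e,X)\ \ge\ -p^e\,(K_X+B)\cdot f_*C-c .$$

### Previous results

Mori proved the cone theorem for smooth varieties in every characteristic [Mor]. For curves in the smooth locus and $B=0$, Theorem 2 is due to Miyaoka and Mori [MM], with the constant $n+1$ due to Jovinelly, Lehmann and Riedl [JLR1]. Kollár extended the deformation method to certain complete intersection and quotient singularities [Kol1].

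In characteristic zero, the cone theorem for pairs is due to Kawamata, Kollár, Reid and Shokurov, and in the lc case to Ambro and Fujino; see [KM, Fuj]. Those proofs use vanishing theorems that fail in characteristic $p$.

In characteristic $p$, the cone theorem for pairs was known for surfaces and, mostly with restrictions on $p$, for threefolds; see [Kee, CTX, BW, HNT]. The best result in higher dimension that I know is Waldron's [Wal]. It treats $\mathbb Q$-factorial lc fourfolds with $p>5$ and $K_X+B$ numerically equivalent to an effective divisor, assuming the existence of log resolutions. It also allows imperfect and mixed characteristic bases, which we do not consider.

Theorem 4 was known for smooth Fano varieties (Campana and Kollár–Miyaoka–Mori; see [Kol2, V.2]) and in characteristic zero (see [Zha, HM] for the klt case). In characteristic $p$ it was known for klt threefolds with $p>5$ [GNT]. Rational chain connectedness of globally $F$-regular varieties was proved recently in [JLR2]. These varieties are of Fano type [SS], so Theorem 4 contains that statement.

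Birkar [Bir, Question 6.4] asked whether $\mathbf B_+(L)$ is covered by $L$-trivial rational curves when $(X,B)$ is klt and both $A$ and $L=K_X+B+A$ are nef and big. Theorem 3 answers this for ample $A$, even for lc pairs. For nef and big $A$, write $A\sim_{\mathbb R}A'+E$ with $A'$ ample and $E\ge0$. Theorem 3, applied with the ample divisor $(1-\epsilon)A+\epsilon A'$, gives a positive answer whenever $(X,B+\epsilon E)$ is lc for some $0<\epsilon<1$. This holds if $(X,B)$ is strongly $F$-regular [HW, SS], the case Birkar singled out. It also holds if $(X,B)$ is klt and $(X,B+E)$ has a log resolution. We do not prove this perturbation property for arbitrary klt pairs, and we do not prove that extremal rays can be contracted.

### Method

We attach formal discs to $C$ and smooth the resulting noncompact curve so that the general fibre maps to the smooth locus $X^{\rm sm}$. Deformations of the general fibre are unobstructed, and after a truncation they can be counted. The special fibre is cut out by one equation, so it has at least as many deformations. These come either from $C$ or from the discs, and log canonicity bounds the contribution of the discs.

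The use of Frobenius is Mori's, and smoothing a curve after attaching teeth goes back to Kollár–Miyaoka–Mori. The relation between discrepancies and dimensions of families of arcs comes from [DL, EMY]; see [Zhu] for characteristic $p$. The truncation is in the spirit of the Grinberg–Kazhdan–Drinfeld theorem [Dri].

## 2. Log canonicity and arcs

Fix an lc pair $(X,B)$, a normal projective compactification $\overline X$, and a finite separable morphism $\pi:\overline X\to\mathbb P^n$. Choose a section $\theta$ of a power of $\pi^*\mathcal O(1)$ whose dehomogenization generates $k(X)$ over $k(\mathbb P^n)$. Choose a nonzero form $h$ that is divisible by the discriminant of $\theta$ and vanishes on $\pi(\operatorname{Supp}B)$. Put
$$G=\pi^{-1}\{h=0\}.$$

A choice of hyperplane at infinity gives coordinates $x=(x_1,\dots,x_n)$ and an affine open set $U=\pi^{-1}(\mathbb A^n)$. We keep the letters $\theta,h$ for the dehomogenizations. Then $h\,\mathcal O(U)\subset k[x][\theta]$, and $x$ is étale on $U\setminus G$. Put
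$$\omega=dx_1\wedge\dots\wedge dx_n,\qquad K_X=\operatorname{div}\omega,\qquad D=K_X+B.$$
Write $D$ as a real linear combination of Cartier divisors $D_\lambda$ supported in $\operatorname{Supp}D$. On $U\cap X$ these supports lie in $G$. So there is an integer $\rho\ge1$ with the following property.

**(2.1)** If $g$ is a local equation of some $D_\lambda$ at a point of $U\cap X$, then $h^\rho g$ and $h^\rho g^{-1}$ are regular there.

A *good arc* is a $k$-morphism $\gamma:\operatorname{Spec}F[[t]]\to U\cap X$, where $F\supset k$ is a field, such that $h(\gamma)\neq0$. The order $\operatorname{ord}_\gamma D$ is defined by linearity. Let $\tau_N(\gamma)$ be the transcendence degree over $k$ of the field generated by the coefficients of $t^0,\dots,t^{N-1}$ in $x_1(\gamma),\dots,x_n(\gamma)$.

**Lemma 2.1.** *Let $\gamma$ be a good arc and $a=\operatorname{ord}_t h(\gamma)$. If $N>(2\rho+2)a$, then*
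$$\tau_N(\gamma)\le nN-\operatorname{ord}_\gamma D .$$

*Proof.* **Making the tail generic.** Replace all coefficients of degree at least $N$ in $x(\gamma)$ by independent variables. This gives $x'\in F'[[t]]^n$, for a purely transcendental extension $F'$ of $F$.

Let $\Phi(x,\cdot)$ be the minimal polynomial of $\theta$. Then $\Phi(x',\theta(\gamma))$ has order at least $N$. The derivative $\Phi'(x',\theta(\gamma))$ has order at most $a$, because the discriminant divides $h$. Since $N>2a$, Hensel's lemma gives a root $\theta'$ of $\Phi(x',\cdot)$ with $\theta'\equiv\theta(\gamma)\bmod t^{N-a}$.

Since $h\,\mathcal O(U)\subset k[x][\theta]$, the point $(x',\theta')$ defines an arc $\gamma'$ on $U$ with $\gamma'\equiv\gamma\bmod t^{N-2a}$. It is a good arc. The functions in (2.1) have order at most $2\rho a<N-2a$ along $\gamma$, so $\operatorname{ord}_{\gamma'}D=\operatorname{ord}_\gamma D$.

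Put $c=nN-\tau_N(\gamma)\ge0$. By construction,
$$\tau_M(\gamma')=nM-c\qquad\text{for all }M\ge N .$$
We must show that $c\ge\operatorname{ord}_{\gamma'}D$.

**An inequality on smooth models.** Let $Y\to\mathbb A^n$ be a generically étale morphism from a smooth variety. Let $\beta$ be an arc on $Y$ lifting $x'$, along which the Jacobian has finite order $j$. Let $l$ be either $0$ or the order along $\beta$ of a smooth divisor $E\subset Y$. We claim that
$$c\ge j+l. \tag{2.2}$$

Shrink $Y$ so that it has étale coordinates $y_1,\dots,y_n$, with $E=\{y_1=0\}$ if $l>0$. Take $M>N+2j+l$. In the $nM$-dimensional variety of maps $\operatorname{Spec}k[t]/t^M\to Y$, let $J$ be the locus where $y_1$ has order at least $l$ and the Jacobian has order $j$. Then $\dim J\le nM-l$.

At a closed point of $J$, the Jacobian matrix has a $j$-dimensional kernel on $(k[t]/t^M)^n$, consisting of multiples of $t^{M-j}$. This follows from the Smith normal form. Adding an element of this kernel to the $y$-coordinates gives another point of $J$. It has the same image in the jets of $\mathbb A^n$, since $2(M-j)\ge M$. Hence the image of $J$ has dimension at most $nM-l-j$. This image contains $x'\bmod t^M$, which proves (2.2).

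**The valuation of $\gamma'$ is divisorial.** The series $x'_i$ are algebraically independent over $k$, as one sees by setting the new variables of degree greater than $N$ equal to zero. So $\gamma'$ defines a valuation $v:k(X)^*\to\mathbb Z$. If $v$ is trivial, then $\operatorname{ord}_{\gamma'}D=0$ and we are done.

Otherwise, start with $Y=\mathbb A^n$. As long as the centre of $v|_{k(x)}$ on $Y$ has codimension at least two, shrink $Y$ so that the centre is smooth, and blow it up. The arc lifts, and its Jacobian order strictly increases. By (2.2) the process stops. So $v|_{k(x)}$, and hence $v$, has residue field of transcendence degree $n-1$. By Zariski's lemma [KM, Lemma 2.45], $v=l\cdot\operatorname{ord}_E$ for a prime divisor $E$ over $X$ and an integer $l\ge1$.

Apply (2.2) to a smooth neighbourhood of the generic point of $E$. Log canonicity says that $1+\operatorname{ord}_E\omega\ge\operatorname{ord}_E D$. Therefore
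$$c\ge l\,(1+\operatorname{ord}_E\omega)\ge l\operatorname{ord}_ED=\operatorname{ord}_{\gamma'}D.\qquad\square$$

## 3. The main estimate

A *smoothing* is a normal integral scheme $\mathcal S$ with a proper surjective morphism to $\operatorname{Spec}k[[s,z]]$, finite away from the closed point, such that the divisor $\mathcal S_0=\{s=0\}$ is reduced.

The normalization of $\mathcal S_0$ has the form
$$C\ \sqcup\ \bigsqcup_i\operatorname{Spec}k[[t_i]],$$
where $C$ is a smooth projective curve, possibly disconnected. We call the other components the *branches*.

The ring $\Lambda=H^0(\mathcal S,\mathcal O)$ is a normal domain, finite over $k[[s,z]]$. Hence it is free, of some rank $m$. The ring $\Lambda/s$ is Cohen–Macaulay and generically reduced, so it is reduced, with normalization $\prod k[[t_i]]$. Put $m_i=\operatorname{ord}_{t_i}z$, so that $\sum m_i=m$. Choose $c_0\ge0$ with
$$z^{c_0}\prod_i k[[t_i]]\subset\Lambda/s. \tag{3.1}$$

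**Proposition 3.1.** *Let $\varphi:\mathcal S\to X$ be a $k$-morphism such that $\varphi(\mathcal S\setminus\mathcal S_0)\subset X^{\rm sm}$ and no branch maps into $G$. Then the induced map $f:C\to X$ satisfies*
$$d:=\dim_{[f]}\operatorname{Hom}(C,X)\ \ge\ -\deg f^*(K_X+B)-nmc_0 .$$

The error term depends on $\mathcal S$ but not on $\varphi$. This is what will allow us to use Frobenius.

*Proof.* Choose the hyperplane at infinity so that all branches map into $U$.

For a Noetherian $k[[s]]$-algebra $A$, put
$$\mathcal S_A=\mathcal S\times_{k[[s,z]]}\operatorname{Spec}A[[z]].$$
This is functorial in $A$, and it agrees with ordinary base change for finite homomorphisms $A\to A'$. If $s=0$ in $A$, the normalization of $\mathcal S_0$ pulls back to a morphism
$$\nu:C_A\sqcup\bigsqcup_i\operatorname{Spec}A[[t_i]]\to\mathcal S_A .$$
If moreover $A$ is a field, flatness of $A[[z]]$ over $k[[z]]$ gives:

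**(3.2)** The map $\mathcal O_{\mathcal S_A}\to\nu_*\mathcal O$ is injective, with cokernel of finite length.

### Step 1. A map with minimal contact

Consider complete discrete valuation rings $V$ with algebraically closed residue field, together with an injective local homomorphism $k[[s]]\to V$. Write $\varpi$ for a uniformizer, $\kappa$ for the residue field, $K$ for the fraction field, and $\mathcal S_\eta=\mathcal S_V[1/\varpi]$. Call a $k$-morphism $\psi:\mathcal S_V\to X$ *admissible* if:

1. $\psi(\mathcal S_\eta)\subset X^{\rm sm}$;
2. the induced arcs $\gamma_i:\operatorname{Spec}\kappa[[t_i]]\to X$ are good;
3. the induced map $C_\kappa\to X$ is obtained from $f$ by base change.

The map $\varphi$ is admissible. Among all admissible $(V,\psi)$, fix one that minimizes $\sum a_i$, where $a_i=\operatorname{ord}_{t_i}h(\gamma_i)$. Let $\psi_0$ be its restriction to $\mathcal S_\kappa$.

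Since $V[[z]]$ is flat over $k[[s,z]]$, the scheme $\mathcal S_V$ is flat over $V$. The ring $Q=V[[z]][1/\varpi]$ is a principal ideal domain whose nonzero ideals are generated by distinguished polynomials. The scheme $\mathcal S_\eta=\operatorname{Spec}(\Lambda\otimes Q)$ is finite and flat over $Q$. Its generic points specialize to generic points of branches, so they map into $U\setminus G$.

### Step 2. Conservation of degree

Let $\Delta$ be a Cartier divisor on $X$ whose support avoids the images of the generic points of the arcs $\gamma_i$. Write $\deg_\eta\Delta$ for the degree over $K$ of its pullback to $\mathcal S_\eta$. Then
$$\deg_\eta\Delta=\deg f^*\Delta+\sum_i\operatorname{ord}_{\gamma_i}\Delta .$$

To prove this, we may assume by linearity that $\Delta$ is effective. Consider the complex $\mathcal O\to\psi^*\mathcal O(\Delta)$ on $\mathcal S_V$, in degrees $-1$ and $0$. Its hypercohomology modules are finite over $V[[z]]$ and vanish at the prime $(\varpi)$. By Weierstrass preparation they are finite over $V$. So the complex has the same Euler characteristic on the generic and special fibres. On the generic fibre this is the left side. On the special fibre it can be computed after pullback by $\nu$, by (3.2), and this gives the right side.

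By condition 1, $\deg_\eta K_X$ and $\deg_\eta B$ are defined separately, and $\deg_\eta B\ge0$. Hence
$$\deg_\eta K_X\le\deg f^*D+\sum_i\operatorname{ord}_{\gamma_i}D. \tag{3.3}$$

### Step 3. A Noetherian deformation ring

Fix a basis of $\Lambda$ over $k[[s,z]]$ and put $r=nm$. Fix an integer $N>(2\rho+2)\max a_i$ that also satisfies the lower bound in Step 4. That bound depends only on $\psi$.

Let $A$ be an Artin local $V$-algebra with residue field $\kappa$, and let $u:\mathcal S_A\to X$ be a $k$-morphism extending $\psi_0$. The open subscheme $\{z\ne0\}=\operatorname{Spec}(\Lambda\otimes A((z)))$ maps into $U\setminus G$. Pulling back the coordinates gives
$$x(u)\in(\Lambda\otimes A((z)))^n=A((z))^r .$$
Let $\operatorname{Def}(A)$ be the set of those $u$ such that
$$x(u)-x(\psi|_{\mathcal S_A})\ \text{ has no terms }z^j\text{ with }j\ge N. \tag{3.4}$$

A map $u$ is the same as a homomorphism of sheaves of $k$-algebras $\psi_0^{-1}\mathcal O_X\to\mathcal O_{\mathcal S_V}\otimes_VA$ lifting the given one. By flatness, $\operatorname{Def}$ therefore commutes with fibre products of Artin rings.

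First-order deformations of $\psi_0$ form the module $\operatorname{Hom}(\psi_0^*\Omega_X,\mathcal O_{\mathcal S_\kappa})$, which is finite over $\kappa[[z]]$. The map $\xi\mapsto dx(\xi)$ from this module to $\kappa((z))^r$ becomes an isomorphism after inverting $z$. So its kernel is finite-dimensional and its image has bounded pole order. Condition (3.4) thus cuts out a finite-dimensional tangent space.

By Schlessinger's criterion [Sch], $\operatorname{Def}$ is pro-represented by a complete Noetherian local $V$-algebra $R$. The scheme $\mathcal S_R$ is proper over $R[[z]]$, which is $\mathfrak m_R$-adically complete. So the universal formal map comes from a morphism
$$u_R:\mathcal S_R\to X$$
by [EGA, 5.4.1]. The map $\psi$ corresponds to a retraction $R\to V$. Let $\mathfrak p$ be its kernel.

### Step 4. The generic fibre has many deformations

We show that
$$\dim R_{\mathfrak p}\ge\iota:=rN-\deg_\eta K_X. \tag{3.5}$$

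Let $\mathcal E$ be the fraction field of the $\varpi$-adic completion of $V((z))$. Its elements are the series $\sum_{j\in\mathbb Z}b_jz^j$ with bounded coefficients $b_j\in K$ that tend to $0$ as $j\to-\infty$. It contains $Q$. Let $\operatorname{pr}:\mathcal E^r\to z^NQ^r$ be the projection onto the terms of degree at least $N$.

The map $dx$ identifies $\mathcal T=H^0(\mathcal S_\eta,\psi^*T_X)$ with a $Q$-lattice in $(\operatorname{Frac}Q)^r\subset\mathcal E^r$. Choose a distinguished polynomial $P$ with $PQ^r\subset\mathcal T$. We require $N\ge\deg P$.

The determinant of $dx$ is the pullback of $\omega$, viewed as a rational section of the line bundle $\psi^*\omega_X$. The index of a lattice is the degree of its determinant, so
$$r\deg P-\dim_K(\mathcal T/PQ^r)=\deg_\eta K_X .$$
By Weierstrass division, $\operatorname{pr}:PQ^r\to z^NQ^r$ is surjective, with kernel of dimension $r(N-\deg P)$. Hence $\operatorname{pr}:\mathcal T\to z^NQ^r$ is surjective, with kernel of dimension $\iota$. Let $\xi_1,\dots,\xi_\iota$ be a basis of this kernel.

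For $l\ge2$, put $A_l=V[w_1,\dots,w_\iota]/(w)^l$. Start with the first-order deformation $\sum w_j\xi_j$ of $\psi|_{\mathcal S_\eta}$. Since $\mathcal S_\eta$ is affine and maps to $X^{\rm sm}$, it extends order by order to a deformation $u$ over $A_l[1/\varpi]$. At each order we use the surjectivity of $\operatorname{pr}|_{\mathcal T}$ to correct the extension so that
$$\operatorname{pr}\big(x(u)-x(\psi)\big)=0 .$$

Now substitute $\varpi^Mw$ for $w$, with $M$ large. Then $u$ extends to a morphism $\mathcal S_{A_l}\to X$ deforming $\psi$. Indeed, cover $\mathcal S_V$ by finitely many affine open sets that map into affine open sets of $X$. The substitution clears the denominators in the pullbacks of finitely many algebra generators, and the resulting maps glue because there is no $\varpi$-torsion. This extension satisfies (3.4) modulo every power of $\varpi$, so it defines a homomorphism $R\to A_l$.

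The induced map $R_{\mathfrak p}\to A_l[1/\varpi]$ is surjective. Otherwise some nonzero linear form on $(w)/(w)^2$ would kill the image of $\mathfrak p$. The corresponding first-order deformation would then be trivial modulo every power of $\varpi$. This is impossible, since it changes $x$ by a nonzero linear combination of the $\xi_j$.

So $R_{\mathfrak p}$ surjects onto $K[w]/(w)^l$ for every $l$. Comparing Hilbert–Samuel functions gives (3.5).

### Step 5. A family with $C$ fixed and constant contact orders

By (3.5), there is a minimal prime $\mathfrak q\subset\mathfrak p$ such that $R'=R/\mathfrak q$ has dimension at least $\iota+1$. Then $\varpi\ne0$ in $R'$, and $\dim R'/\varpi\ge\iota$.

Restricting $u_R$ to $C$ gives a morphism $\operatorname{Spec}R'/\varpi\to\operatorname{Hom}(C,X)_\kappa$ that sends the closed point to $[f]$. Its fibre over $[f]$ has dimension at least $\iota-d$. Choose an irreducible component $\operatorname{Spec}A$ of this fibre, with $A=R'/\mathfrak r$ a domain, such that
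$$\dim A\ge\iota-d. \tag{3.6}$$
Let $F=\operatorname{Frac}A$. The branches give morphisms $\operatorname{Spec}A[[t_i]]\to U\cap X$, and hence good arcs $\gamma_i^F$ over $F$ with $\operatorname{ord}h(\gamma_i^F)\le a_i$. We claim that
$$\operatorname{ord}h(\gamma_i^F)=a_i,\qquad\operatorname{ord}_{\gamma_i^F}D=\operatorname{ord}_{\gamma_i}D. \tag{3.7}$$

Let $\Sigma\subset\mathcal S_{R'}$ be the preimage of $\operatorname{Sing}X$. Its image in $\operatorname{Spec}R'[[z]]$ is closed and does not contain the generic point of $\operatorname{Spec}\kappa[[z]]$. By Weierstrass preparation this image is finite over $R'$. So the image of $\Sigma$ in $\operatorname{Spec}R'$ is closed. It does not contain $\mathfrak p$, because the fibre of $\mathcal S_{R'}$ over $\mathfrak p$ is $\mathcal S_\eta$. Hence it does not contain the generic point of $\operatorname{Spec}R'$.

Choose a discrete valuation ring of $\operatorname{Frac}R'$ dominating $R'_{\mathfrak r}$, and extend it to a complete discrete valuation ring $V'$ with algebraically closed residue field. The composite $\mathcal S_{V'}\to\mathcal S_{R'}\to X$ is admissible. Condition 1 follows from the previous paragraph, since $R'\to V'$ is injective. Condition 3 follows from the choice of $A$. The arcs are obtained from the $\gamma_i^F$ by field extension, which gives condition 2. The minimality of $\sum a_i$ now gives the first equality in (3.7).

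For the second equality, pull back the two functions in (2.1) to $A[[t_i]]$. The order of each over $F$ is at most its order over $\kappa$. The sum of the two orders is $2\rho a_i$ in both cases. So neither order changes, and (3.7) follows.

### Step 6. Bounding the contribution of the branches

Put $N_i=m_i(N+c_0)$. Let $A_0\subset A$ be the $\kappa$-algebra generated by the coefficients of degree less than $N_i$ in the pullbacks of $x_1,\dots,x_n$ to $A[[t_i]]$, for all $i$.

We claim that $\mathfrak m_A\cap A_0$ generates $\mathfrak m_A$. Take a tangent vector to $\operatorname{Spec}A$ that kills $\mathfrak m_A\cap A_0$, and let $\xi\in\operatorname{Hom}(\psi_0^*\Omega_X,\mathcal O_{\mathcal S_\kappa})$ be the corresponding deformation. On each branch, $dx(\xi)$ is divisible by $z^{N+c_0}$. By (3.1) we get $dx(\xi)\in z^N\kappa[[z]]^r$, and then (3.4) gives $dx(\xi)=0$. So $\xi$ vanishes on every branch. It also vanishes on $C_\kappa$, by the choice of $A$. By (3.2), $\xi=0$. This proves the claim.

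Thus $A$ is a quotient of a completion of the finitely generated domain $A_0$. Lemma 2.1 applies to each $\gamma_i^F$, by (3.7) and the choice of $N$. It gives
$$\dim A\le\operatorname{trdeg}_\kappa A_0\le\sum_i\tau_{N_i}(\gamma_i^F)\le r(N+c_0)-\sum_i\operatorname{ord}_{\gamma_i}D .$$
On the other hand, (3.6), the definition of $\iota$ and (3.3) give
$$\dim A\ge rN-\deg f^*D-\sum_i\operatorname{ord}_{\gamma_i}D-d .$$
Comparing the two bounds yields $d\ge-\deg f^*D-rc_0$. $\square$

## 4. Existence of smoothings and proof of Theorem 5

**Lemma 4.1.** *Suppose $n\ge3$, and let $\Gamma\subset X$ be an integral projective curve. There are a smoothing $\mathcal S$ and a morphism $\varphi$ as in Proposition 3.1 with $f(C)=\Gamma$.*

*Proof.* Let $\mu:Y\to\overline X$ be the blow-up of $\Gamma$, with exceptional Cartier divisor $E$. Let $H$ be an ample Cartier divisor on $\overline X$, and put $M=a\mu^*H-E$ with $a\gg0$. Then $M$ is ample. For each component $E_j$ of $E$,
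$$(-E)\cdot M^{n-2}\cdot E_j=(n-2)\,a\,\mu^*H\cdot(-E)^{n-2}\cdot E_j+(-E)^{n-1}\cdot E_j>0 .$$
Indeed, $-E$ is $\mu$-ample. If $E_j$ dominates $\Gamma$, the coefficient of $a$ is positive. Otherwise the first term vanishes and the second is positive.

Intersect $n-2$ general members of a very ample multiple of $M$. By Bertini's theorem we obtain an irreducible surface $S_1\not\subset\mu^{-1}(G)$ with the following properties:

- each $S_1\cap E_j$ is an irreducible curve of negative $E$-degree;
- at least one of these curves dominates $\Gamma$;
- $S_1\setminus E$ meets $\mu^{-1}(\operatorname{Sing}\overline X)$ in a finite set.

Let $S$ be a resolution of the surface $S_1$, and let $Z\subset S$ be a connected component of the preimage of $E$ that dominates $\Gamma$. The part of the pullback of $E$ supported on $Z$ has nonpositive degree on every component of $Z$, and negative degree on some component. So the intersection matrix of $Z$ is negative definite.

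By Artin's theorem [Art, Corollary 6.12], $Z$ can be contracted to a point $o$ of a normal algebraic space. Let $W$ be a small affine étale neighbourhood of $o$, and let $S_W\to W$ be the pulled-back contraction. After shrinking $W$, the surface $S_W$ maps into $X$, and $S_W\setminus Z$ maps into $X^{\rm sm}$.

Choose a nonzero function on $W$ that vanishes at $o$, but not identically on any curve whose strict transform maps into $G$. It defines a flat morphism $S_W\to\mathbb A^1$. The reduced fibre theorem [St, Tag 09IL] gives a finite cover $\Delta\to\mathbb A^1$ by a smooth curve such that the normalization of $S_W\times_{\mathbb A^1}\Delta$ has generically reduced fibres over $\Delta$. These fibres are then reduced, by normality.

Let $S'$ be a component of this normalization, and let $W'$ be the normalization of $W$ in $k(S')$. Choose $o'\in W'$ over $o$ whose fibre in $S'$ dominates $\Gamma$. Let $s$ be a local parameter of $\Delta$ at the image of $o'$, and extend it to a system of parameters $s,z$ of $\Lambda=\widehat{\mathcal O}_{W',o'}$. Put
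$$\mathcal S=S'\times_{W'}\operatorname{Spec}\Lambda .$$
By excellence, $\mathcal S$ is normal and $\mathcal S_0$ is reduced. So $\mathcal S$ is a smoothing, and its map to $X$ has the required properties. $\square$

*Proof of Theorem 5.* If $n\le2$, replace $(X,B)$ by its product with $\mathbb A^2$. The product is lc because $(X,B)$ has a log resolution, and the dimensions of the Hom schemes increase by $2$. So assume $n\ge3$, and take $\mathcal S$ and $\varphi$ from Lemma 4.1.

Let $\mathcal S^{(e)}$ be the scheme $\mathcal S$ with its $k$-structure twisted so that the $e$-th absolute Frobenius $\mathcal S^{(e)}\to\mathcal S$ is $k$-linear. Since $k$ is perfect, $\mathcal S^{(e)}$ is a smoothing with the same $s,z,m,c_0$. The composite $\mathcal S^{(e)}\to X$ satisfies the hypotheses of Proposition 3.1, which are set-theoretic. Hence, for all $e$,
$$\dim_{[f_e]}\operatorname{Hom}(C_e,X)\ge-p^e\deg f^*(K_X+B)-nmc_0 .$$
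Both the dimension and the degree are sums over the components of $C$. A contracted component has degree $0$ and contributes $n$ to the dimension. So one of the finitely many components that dominate $\Gamma$ satisfies the required inequality for infinitely many $e$. $\square$

## 5. Breaking curves

Let $X\to T$ be projective, with $T$ quasi-projective, and let $H$ be relatively ample. We use two standard facts.

**(F1)** Curves in fibres of bounded $H$-degree have only finitely many classes in $N_1(X/T)$.

**(F2)** In each fibre, the union of the rational curves of $H$-degree at most a given number is closed. Indeed, these curves form a bounded family, and every component of a limit of rational curves is rational.

The idea of breaking at many marked points simultaneously, which gives the constant $n+1$, is from [JLR1]. We include a proof of the form we need.

**Lemma 5.1.** *Let $C$ be a smooth connected projective curve of genus $g$, with distinct points $c_1,\dots,c_b$, where $b\ge1$. Let $f:C\to X$ be a nonconstant map into a fibre $W$, with*
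$$\dim_{[f]}\operatorname{Hom}(C,X)\ge(n+1)b+g.$$
*Then there are a smooth connected projective curve $\Delta$, points $\delta_0,\delta_1\in\Delta$, a sequence of point blow-ups $S\to\Delta\times C$ away from $\{\delta_0\}\times C$, and a morphism $\Psi:S\to W$ such that:*

1. *$\Psi$ restricts to $f$ on $\{\delta_0\}\times C$, and maps the strict transform of $\Delta\times\{c_i\}$ to $f(c_i)$;*
2. *the restriction $f'$ of $\Psi$ to the strict transform of $\{\delta_1\}\times C$ satisfies*
$$f_*C\equiv f'_*C+\ell_1+\dots+\ell_b+(\text{an effective cycle}),$$
*where $\ell_i$ is a rational curve through $f(c_i)$.*

*Proof.* Embed $W$ in $\mathbb P^M$ by a very ample line bundle $\mathcal O_X(1)$, and put $\mathcal L=f^*\mathcal O_X(1)$. Fixing the images of the $c_i$ and the pullback of $\mathcal O_X(1)$ lowers the dimension at $[f]$ by at most $nb+g$. So there is an irreducible family of such maps that contains $f$ and has dimension at least $b$. Its members are contracted over $T$, so they map into $W$.

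This family injects into the projective space of nonzero $(M+1)$-tuples of sections of $\mathcal L$. Let $\mathcal H$ be the closure of its image. For $\sigma\in\mathcal H$, the vector $\sigma(c_i)$ lies on the line that represents $f(c_i)$. So the condition $\sigma(c_i)=0$ is a single linear condition on $\mathcal H$. Since $\dim\mathcal H\ge b$, some $\sigma_1\in\mathcal H$ vanishes at all the $c_i$.

Choose $\Delta\to\mathcal H$ with $\delta_0\mapsto f$ and $\delta_1\mapsto\sigma_1$. The resulting linear system on $\Delta\times C$ has no base point over $\delta_0$ and does not vanish identically on any fibre over $\Delta$. So its base locus is finite. It defines a rational map to $W$ that is undefined at each $(\delta_1,c_i)$. Resolving this map gives $\Psi$ satisfying (1).

The exceptional tree of rational curves over $(\delta_1,c_i)$ is not contracted by $\Psi$, and it meets the strict transform of $\Delta\times\{c_i\}$. So one of its components maps onto a rational curve through $f(c_i)$. Comparing the fibres of $S$ over $\delta_0$ and $\delta_1$ gives (2). $\square$

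*Proof of Theorem 2.* Take $f:C\to\Gamma$ and $c$ from Theorem 5. For infinitely many $e$, Lemma 5.1 applies to $f_e$ with
$$b_e=\left\lfloor\frac{-p^e(K_X+B)\cdot f_*C-c-g(C)}{n+1}\right\rfloor .$$
Among any $b_e$ distinct points of $C_e$, at least one therefore maps to a point on a rational curve of $H$-degree at most $p^e(H\cdot f_*C)/b_e$. These numbers converge to the bound in the theorem. By (F1), for large $e$ the curves satisfy that bound exactly. So the conclusion holds at all but finitely many points of $\Gamma$, and by (F2) it holds at every point. $\square$

## 6. Proofs of the remaining theorems

We again write $D=K_X+B$.

*Proof of Theorem 1.* First let $\mathsf R$ be a $D$-negative *exposed* ray. This means that $\mathsf R=L^\perp\cap\overline{NE}(X/T)$ for a relatively nef $\mathbb R$-divisor $L$. By Kleiman's criterion, $H_t=tL-D$ is relatively ample for all $t\ge t_0$, for some $t_0$.

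Fix such a $t$ and let $\epsilon>0$. The linear form $-(1+\epsilon)D-H_t$ is positive on $\mathsf R$, so it is positive on some integral curve $\Gamma$ in a fibre. Thus
$$0<H_t\cdot\Gamma<(1+\epsilon)(-D\cdot\Gamma).$$
Theorem 2 gives a rational curve of $H_t$-degree at most $(1+\epsilon)(n+1)$. Taking $\epsilon$ small and using (F1), we obtain a rational curve $\ell_t$ with $H_t\cdot\ell_t\le n+1$.

All the $\ell_t$ have $H_{t_0}$-degree at most $n+1$. By (F1), a single class $[\ell]$ occurs for arbitrarily large $t$. Then $L\cdot\ell=0$, so $\ell$ spans $\mathsf R$, and $-D\cdot\ell\le n+1$.

If $\mathsf R$ is $(D+H)$-negative, then $H\cdot\ell<n+1$. So there are only finitely many $(D+H)$-negative exposed rays. By Straszewicz's theorem, applied to a compact base of the cone, every extremal ray is a limit of exposed rays. Hence every $(D+H)$-negative extremal ray is one of these finitely many.

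Every $D$-negative ray is $(D+H/j)$-negative for some integer $j\ge1$. This gives the assertions about the rays. The decomposition follows because a closed convex cone containing no line is the sum of its extremal rays. $\square$

*Proof of Theorem 3.* By [Bir, Theorems 1.3 and 1.5], $\mathbf B_+(L)$ is the union of the subvarieties $Z$ of dimension $d\ge1$ with $L^d\cdot Z=0$. In particular, it contains every $L$-trivial curve. It remains to cover each such $Z$.

By (F1), we can fix $t>0$ so large that every curve with $(A+tL)\cdot\ell\le n+1$ has $L\cdot\ell=0$.

Let $j<d$ be maximal with $L^j\cdot A^{d-j}\cdot Z>0$. As $\epsilon\to0$,
$$L\cdot(L+\epsilon A)^{d-1}\cdot Z=O(\epsilon^{d-j}),\qquad A\cdot(L+\epsilon A)^{d-1}\cdot Z\ge\epsilon^{d-1-j}\,L^j\cdot A^{d-j}\cdot Z .$$
Approximate $L+\epsilon A$ by an ample $\mathbb Q$-divisor and take general complete intersections in $Z$. For any $0<\delta<1$, this gives integral curves $\Gamma$ that cover a dense subset of $Z$ and satisfy $L\cdot\Gamma<\delta\,A\cdot\Gamma$.

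Since $-D=A-L$, Theorem 2 gives, through every point of such a $\Gamma$, a rational curve with
$$(A+tL)\cdot\ell\le(n+1)\frac{1+t\delta}{1-\delta}.$$
For small $\delta$, (F1) improves the bound to $n+1$. By (F2), such a curve passes through every point of $Z$. It is $L$-trivial by the choice of $t$. $\square$

*Proof of Theorem 4.* We may assume that $k$ is uncountable. Indeed, log canonicity is preserved by extensions of algebraically closed fields: a divisor with negative log discrepancy over the larger field could be spread out and specialized to one over $k$.

Consider the maximal rationally chain connected fibration [Kol2, IV.5.2]. It is a proper morphism $X^\circ\to Z^\circ$ from a dense open subset of $X$, with rationally chain connected fibres. Every rational curve that meets a very general fibre is contained in that fibre. We must show that $Z^\circ$ is a point.

Suppose not. After shrinking $Z^\circ$, pull back a nonconstant regular function on it to obtain a function $y$ on $X^\circ$. Call a map $f:C\to X$ from a smooth connected projective curve *horizontal* if its image meets a very general fibre and $y\circ f$ is nonconstant. Put $H=-D$ and
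$$\mu(f)=\frac{H\cdot f_*C}{\deg(y\circ f)} .$$
This number depends only on the image of $f$.

The numbers $\mu(f)$ have a positive lower bound. To see this, choose an ample Cartier divisor $H'$ such that the ideal of denominators of $y$, twisted by $H'$, is globally generated. For each horizontal $f$, we can write $y$ as a quotient of two sections of $H'$ whose denominator does not vanish identically on $f(C)$. So $\deg(y\circ f)\le H'\cdot f_*C$.

Choose $0<\epsilon<1$ such that every curve has $H$-degree at least $\epsilon$. Given a horizontal map, Theorem 5 lets us replace it by a map $f$ with the same image to which Lemma 5.1 applies with $b\ge(H\cdot f_*C)/(n+2)$. Choose $c_1$ so that $f(c_1)$ lies in a very general fibre. The lemma gives a map $f'$ with
$$H\cdot f'_*C\le\Big(1-\frac{\epsilon}{n+2}\Big)H\cdot f_*C .$$

The fibre of $S\to C$ over $c_1$ is connected. It consists of rational curves and one curve that maps to $f(c_1)$. So it maps into the very general fibre through $f(c_1)$. Hence $y\circ\Psi$ is regular on the preimage of a neighbourhood of $c_1$, and it is constant on the fibres of $S\to C$ there. It follows that $y\circ f'=y\circ f$ and that $f'$ is horizontal. Therefore
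$$\mu(f')\le\Big(1-\frac{\epsilon}{n+2}\Big)\mu(f).$$
Iterating contradicts the positive lower bound. $\square$
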